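\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[paper=letterpaper,margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\cost}{\mathcal{L}}
\newcommand{\DL}{\mathfrak{L}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\BB}{\mathrm{BB}}
\newcommand{\bx}{\mathsf{B}}
\newcommand{\pt}{\mathbf{p}}
\newcommand{\norm}[1]{\Vert #1\Vert}

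\title{Lower-tail limit shapes of the KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We condition the Kardar--Parisi--Zhang equation on its height at time $2T$ being very low, at depth $\lambda$.
We prove that the conditioned spacetime profile has a deterministic limit shape throughout the lower tail $\lambda\gg(1+T)^{1/3}$, for the delta initial condition and for general deterministic ones, and we find the exponential rate of the conditioning event.
For the delta initial condition and $\lambda\gg T$, which includes every fixed time, the shape is the one previously obtained as an iterated limit in the weak noise theory.
For $\lambda\ll T$ it is a different explicit function, which is also the lower-tail limit shape of the directed landscape.
We also obtain the exact lower-tail rate function for the flat initial condition.
\end{abstract}

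\maketitle

\section{Introduction}

This paper concerns the shape that the Kardar--Parisi--Zhang (KPZ) equation takes when its height at one point is conditioned to be very low.
Let $\calZ(s,y;t,x)$ be the fundamental solution of the Stochastic Heat Equation $\partial_t\calZ=\frac12\partial_{xx}\calZ+\xi\calZ$, where $\xi$ is the spacetime white noise.
Given a time scale $T>0$ and a depth $\lambda>0$, put
\begin{align}
	\label{e.Z}
	Z(s,y;t,x):=\sqrt{\lambda T}\,e^{T(t-s)/24}\,\calZ\big(Ts,\sqrt{\lambda T}y;Tt,\sqrt{\lambda T}x\big),
	\qquad
	h(t,x):=\frac1\lambda\log\int Z(0,y;t,x)\,\mu(\d y).
\end{align}
Here $\mu$ is either the Dirac mass at $0$ (the delta initial condition), or $e^{\lambda f(y)}\d y$ for a fixed continuous function $f$ that is bounded above.
In the first case we set $f(0):=0$ and $f:=-\infty$ elsewhere.
Thus $h$ is a rescaled solution of the KPZ equation, with its linear drift removed.
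We condition on the event
\begin{align*}
	A:=\{h(2,0)\le-1\}.
\end{align*}

The \emph{weak noise theory} studies this conditioning when $T\to0$ with $\lambda$ fixed.
The Freidlin--Wentzell large deviation principle of \cite{LT21} then reduces the problem to a deterministic minimization, whose solution is called the most probable shape.
For the delta initial condition, Lin and Tsai \cite{LT22} proved that the most probable shape converges locally uniformly, as $\lambda\to\infty$, to an explicit function $h_*$ predicted in \cite{KK09,MKV16,KMS16}.
Lions and Souganidis \cite{LS24} later studied this inviscid limit by methods from mean field games.
These results concern an iterated limit, $T\to0$ first and $\lambda\to\infty$ second, and do not describe the conditioned equation at any positive $T$.
Liu and Zhang \cite{LZ25} list the lower-tail limits of the KPZ equation and of the KPZ fixed point as an open problem.

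We find the limit shape in the whole lower tail.
Set
\begin{align*}
	K=K(T,\lambda):=\lambda\,(1+T)^{-1/3},
	\qquad
	S=S(T,\lambda):=\min\big\{\lambda^3T^{-1},\,\lambda^{5/2}T^{-1/2}\big\}.
\end{align*}
A sequence of parameters $(T,\lambda)=(T_n,\lambda_n)$ is \textbf{in the regime} $z\in[0,\infty]$ if $K\to\infty$ and $\lambda/T\to z$.
Every sequence with $K\to\infty$ has a subsequence in some regime.

The limit is described by a variational problem.
Let $h^0(t,x):=\sup_y\{f(y)-\frac{(x-y)^2}{2t}\}$.
Call $(\phi,\rho)$ \textbf{admissible} if $\phi\in C((0,2]\times\R)$ is bounded above, $0\le\rho\in L^1_{\mathrm{loc}}((0,2)\times\R)$, and
\begin{align}
	\label{e.A1}
	&\partial_t\phi+v\,\partial_x\phi\ge-\tfrac12v^2-\rho\quad\text{in distributions, for every }v\in\R,\\
	\label{e.A2}
	&\liminf_{t\to0}\,\inf_{|x|\le R}(\phi-h^0)(t,x)\ge0\quad\text{for every }R,\\
	\label{e.A3}
	&\phi(2,0)\le-1.
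\end{align}
For smooth $\phi$, the condition \eqref{e.A1} reads $\rho_\phi:=\frac12(\partial_x\phi)^2-\partial_t\phi\le\rho$, so $\rho$ measures how much the growth is slowed down.
The price of slowing it down in a strip is
\begin{align}
	\label{e.Lambda}
	\Lambda^{T,\lambda}(L,\rho):=-\frac1{LS}\log\P\big[E(L,\rho)\big],
	\qquad
	E(L,\rho):=\Big\{\sqrt{2\pi/\lambda}\;Z(0,y;1,x)\le e^{-\lambda\rho}\ \ \forall x,y\in[0,L]\Big\}.
\end{align}
Define the local costs
\begin{align}
	\label{e.cost}
	\cost_\infty(\rho):=\frac12\rho_+^2,
	\qquad
	\cost_0(\rho):=\frac{4\sqrt6}{5\pi}\rho_+^{5/2},
	\qquad
	\cost_z(\rho):=\liminf_{L\to\infty}\,\liminf_{T\to\infty}\Lambda^{T,zT}(L,\rho)\ \text{ for }z\in(0,\infty),
\end{align}
and consider the problem
\begin{align}
	\label{e.problem}
	I(\cost):=\inf\Big\{\int_0^2\!\!\int_\R\cost(\rho)\,\d x\,\d t\,:\,(\phi,\rho)\text{ admissible}\Big\}.
\end{align}
Here is our main result.

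\begin{thm}
\label{t.main}
Fix $z\in[0,\infty]$ and an initial condition as above.
The function $\cost_z$ is finite and strictly convex on $[0,\infty)$.
The infimum $I(\cost_z)$ is finite and attained, and among the minimizers there is a pointwise smallest $\phi$, denoted by $\phi_z$.
Along every sequence in the regime $z$, we have $-\frac1S\log\P[A]\to I(\cost_z)$ and, for every $\delta>0$,
\begin{align*}
	\P\Big[\,\sup\big\{|h-\phi_z|(t,x):(t,x)\in[\delta,2]\times[-\delta^{-1},\delta^{-1}]\big\}>\delta\ \Big|\ A\Big]\longrightarrow0.
\end{align*}
\end{thm}

For the delta initial condition, the two extreme shapes are explicit.
Parameterize $t\in[0,2]$ by $\vartheta\in[0,\pi]$, and define $\ell(t)$ and $q(t)$ by
\begin{align}
	\label{e.param}
	\begin{aligned}
	z=\infty:&\quad t=\tfrac1\pi(2\vartheta-\sin2\vartheta),&&\ell=\tfrac2\pi\sin^2\vartheta,&&q=\tfrac14\sin^{-2}\vartheta,\\
	z=0:&\quad t=1-\tfrac32\cos\vartheta+\tfrac12\cos^3\vartheta,&&\ell=\tfrac1{\sqrt2}\sin^3\vartheta,&&q=\tfrac13\sin^{-2}\vartheta.
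	\end{aligned}
\end{align}

\begin{thm}
\label{t.explicit}
Take the delta initial condition and $z\in\{0,\infty\}$, and let $\rho_z(t,x):=q(t)(1-x^2/\ell(t)^2)_+$. Then
\begin{align}
	\label{e.explicit}
	\phi_z(t,x)=-\inf\Big\{\int_0^t\big(\tfrac12\dot\gamma^2+\rho_z(u,\gamma(u))\big)\d u\,:\,\gamma\in H^1[0,t],\ \gamma(0)=0,\ \gamma(t)=x\Big\}.
\end{align}
Moreover $I(\cost_\infty)=\frac4{15\pi}$ and $I(\cost_0)=\frac1{12}$.
In the lens $\{|x|\le\ell(t),\ 0<t<2\}$,
\begin{align*}
	\phi_\infty=-\frac\vartheta\pi-\frac{\pi\cos\vartheta}{4\sin^3\vartheta}\,x^2,
	\qquad
	\phi_0=-\frac{1-\cos\vartheta}2-\frac{\cos\vartheta}{\sin^4\vartheta}\,x^2.
\end{align*}
\end{thm}

The function $\phi_\infty$ is the $h_*$ of \cite{LT22}.
So $h_*$ is the limit shape of the random equation whenever $\lambda\gg1+T$, whether $T$ tends to zero, stays fixed, or grows.
It is not the limit shape when $\lambda\ll T$.
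For $0<z<\infty$ we do not have closed formulas for $\cost_z$ or $\phi_z$; they are characterized by \eqref{e.cost} and \eqref{e.problem}.

Let us state two consequences.
Wu \cite{Wu23} proved that, in law and locally uniformly on $\{s<t\}$,
\begin{align}
	\label{e.wu}
	u^{-1/3}\big(\log\calZ(us,u^{2/3}y;ut,u^{2/3}x)+\tfrac{u(t-s)}{24}\big)\longrightarrow\DL(s,y;t,x)\quad\text{as }u\to\infty,
\end{align}
where $2^{1/3}\DL(s,2^{1/3}y;t,2^{1/3}x)$ is the directed landscape of \cite{DOV22}.

\begin{cor}
\label{c.DL}
Conditioned on $\DL(0,0;2,0)\le-\kappa$, the function $\kappa^{-1}\DL(0,0;t,\sqrt\kappa\,x)$ converges as $\kappa\to\infty$ to the $\phi_0$ of Theorem~\ref{t.explicit}, in probability and locally uniformly on $(0,2]\times\R$.
\end{cor}

The second consequence involves the one-point rate function for the delta initial condition,
\begin{align*}
	\Phi(z):=\tfrac4{15\pi^6}(1+\pi^2z)^{5/2}-\tfrac4{15\pi^6}-\tfrac2{3\pi^4}z-\tfrac1{2\pi^2}z^2.
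\end{align*}

\begin{cor}
\label{c.flat}
For the flat initial condition, as $K(T,\lambda)\to\infty$,
\begin{align*}
	-\log\P\Big[\log\int_\R\calZ(0,y;T,0)\,\d y+\frac T{24}\le-\lambda\Big]=(1+o(1))\,\frac{T^2}2\,\Phi\Big(\frac{2\lambda}T\Big).
\end{align*}
In particular, for fixed $T$ the left side is asymptotic to $\frac{8\sqrt2}{15\pi}\lambda^{5/2}T^{-1/2}$.
\end{cor}

Let us describe the proof.
In the weak noise theory the conditioning shifts the noise by a deterministic function.
This mechanism costs $\frac12\rho^2$, and it is no longer optimal when $\lambda\ll T$.
We therefore work directly with probabilities, using that $\log Z$ is an increasing and convex function of the noise.
Monotonicity lets us glue the local events in \eqref{e.Lambda}, which gives a lower bound on $\P[A]$.
Convexity, through Pr\'ekopa's theorem, lets us replace a profile by its mollification without losing probability.
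This reduces the matching upper bound to smooth profiles, for which it follows from independence.
Convexity, through Ehrhard's inequality, also makes the local cost strictly convex, and this forces the limit to be unique.

We close with some related works.
The function $\Phi$ was predicted in \cite{SMP17} and established in \cite{Tsa22,CC22,CCR22}, following the bounds of \cite{CG20b}.
For general initial conditions, \cite{CG20a} gives tail bounds without sharp constants, and \cite{QR26} finds the cubic lower tail of the KPZ fixed point for parabolic initial conditions.
The fixed-time constant in Corollary~\ref{c.flat} is the one predicted in \cite{MKV16}, and \cite{SM18} used time reversal to compute the flat rate function at short times.
A $5/2$ power of the same kind as $\cost_0$ appears in the work of Derrida and Lebowitz \cite{DL98} on the exclusion process on a ring.
Building a large deviation from local events and an integral of a local cost is a scheme that we borrow from first passage percolation \cite{BGS21,Ver24}.
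Limit shapes in the upper tail are obtained in \cite{GLLT23,GH22,LT23,DDV24}, by different methods.

\subsection*{Outline}
Section~\ref{s.tools} collects notation and tools, and Section~\ref{s.uniform} proves uniform bounds on $Z$.
Sections~\ref{s.lower} and~\ref{s.upper} prove the lower and upper bounds on probabilities in terms of an abstract local cost.
Section~\ref{s.shape} deduces the limit shape, and Section~\ref{s.cost} identifies the cost.
Section~\ref{s.cor} proves the corollaries.
Theorem~\ref{t.explicit} is a deterministic statement, proved independently in Appendix~\ref{s.explicit}.

\section{Notation and tools}
\label{s.tools}

We write $C,c$ for positive constants, and $F:=\sup f$.
Note that $\lambda\ge K$, and that $S\ge K^{5/2}$ when $K\ge1$.

\subsection{Symmetries}
By \cite[Section~2]{AJRS}, the kernel $Z$ has a continuous and positive version with the semigroup property.
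Let $p_\lambda(t,x):=\sqrt{\lambda/(2\pi t)}\,e^{-\lambda x^2/(2t)}$, and define functions of $(s,y;t,x)$ by
\begin{align*}
	\zeta:=\frac{Z}{p_\lambda(t-s,x-y)},
	\qquad
	\chi:=\frac1\lambda\log\zeta,
	\qquad
	\HH:=\chi-\frac{(x-y)^2}{2(t-s)}.
\end{align*}
Thus $E(L,\rho)=\{\HH(0,y;1,x)\le-\rho\ \forall x,y\in[0,L]\}$.
The law of $\chi$ is invariant under translations, time reversal, and the shears $(s,y;t,x)\mapsto(s,y+vs;t,x+vt)$.
The law of $\zeta(s,y;t,x)$ depends only on $u=T(t-s)$, and we write $\zeta_u$ for a variable with this law.
From \eqref{e.Z},
\begin{align}
	\label{e.scaling}
	\chi^{T,\lambda}\big(\delta s,\sqrt{a\delta}\,y;\delta t,\sqrt{a\delta}\,x\big)=a\,\chi^{\delta T,a\lambda}(s,y;t,x),
	\qquad
	S(\delta T,\delta\lambda)=\delta^2S(T,\lambda).
\end{align}

We will use these symmetries in the following form.
Let $\psi^\sharp$ be an affine function with $\partial_x\psi^\sharp=\theta$ and $\rho_{\psi^\sharp}=\rho$, and let $\Gamma(t,x):=(s_0+\delta t,\,x_0+\delta(x-\theta t))$. Then
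\begin{align}
	\label{e.cell}
	\delta\,Z\big(\Gamma(s,y);\Gamma(t,x)\big)\,e^{\lambda\psi^\sharp(\Gamma(s,y))-\lambda\psi^\sharp(\Gamma(t,x))}=Z'(s,y;t,x)\,e^{\lambda'\rho(t-s)}.
\end{align}
Here $Z'$ is the kernel with parameters $(T',\lambda'):=(\delta T,\delta\lambda)$, driven by the noise pulled back by $\Gamma$.

\subsection{The Feynman--Kac formula}
From now on $\xi$ denotes the rescaled standard white noise, so that
\begin{align*}
	\partial_tZ=\tfrac1{2\lambda}\partial_{xx}Z+\big(\lambda\sigma\xi+\tfrac T{24}\big)Z,
	\qquad
	\sigma^{-2}:=\lambda^{5/2}T^{-1/2}\ge S.
\end{align*}
Let $\BB(s,y;t,x)$ be the law of the Brownian bridge with variance parameter $1/\lambda$.
For a finite measure $\pi$ on $C[s,t]$ with $k$-point densities $\pi_k$, consider the chaos series
\begin{align*}
	Z(\pi):=e^{T(t-s)/24}\sum_{k\ge0}(\lambda\sigma)^k\int_{s<u_1<\dots<u_k<t}\int_{\R^k}\pi_k(u_1,w_1;\dots;u_k,w_k)\prod_{i=1}^k\xi(\d u_i\,\d w_i).
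\end{align*}
We have $Z(\BB(s,y;t,x))=\zeta(s,y;t,x)$.
The series converges in $L^2$ for mixtures of bridges, for the measures that they dominate, and for shifts of these by a deterministic path.
We use only such $\pi$.
The series shows that a shift of $\pi$ does not change the law of $Z(\pi)$.
It also shows that, if the paths stay in a compact region, then $Z(\pi)$ depends only on the noise there, and adding a constant $r$ to the noise there multiplies $Z(\pi)$ by $e^{\lambda\sigma r(t-s)}$.

Let $\calF_N$ be generated by the independent standard Gaussians $g_Q:=|Q|^{-1/2}\xi(Q)$, where $Q$ runs over the dyadic squares of side $2^{-N}$ in $[-N,N]^2$.
Comparing chaos expansions gives
\begin{align}
	\label{e.FK}
	\E[Z(\pi)|\calF_N]=e^{\frac{T(t-s)}{24}}\int\exp\Big(\sum_Q\big(a_Q(\gamma)g_Q-\tfrac12a_Q(\gamma)^2\big)\Big)\pi(\d\gamma),
	\quad
	a_Q(\gamma):=\frac{\lambda\sigma}{|Q|^{1/2}}\int_s^t\ind_Q(u,\gamma(u))\,\d u.
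\end{align}
Hence $Z(\pi)$ is nonnegative and countably additive in $\pi$.
We call a countable intersection of events of the form $\{Z(\pi)\le a\}$ \textbf{decreasing}.
Examples are $A$ and, by continuity, $E(L,\rho)$.

\begin{lem}
\label{l.gauss}
Let $\pi_1,\pi_2,\ldots$ be measures as above.
\begin{enumerate}
\item[(a)] Decreasing events are positively correlated.
\item[(b)] If $\Psi_i(\theta,\gamma)$ is bounded in $\gamma$ and affine in $\theta\in\R^k$, then $\theta\mapsto\P[Z(e^{\Psi_i(\theta,\cdot)}\pi_i)\le1\ \forall i]$ is log-concave.
\item[(c)] With $\mathsf N$ the standard normal distribution function, $a\mapsto\mathsf N^{-1}(\P[Z(\pi_i)\le e^a\ \forall i])$ is concave.
\end{enumerate}
\end{lem}

\begin{proof}
The logarithm of \eqref{e.FK} is increasing in each $g_Q$.
After inserting the weight $e^{\Psi_i}$, it is jointly convex in $((g_Q)_Q,\theta)$, by H\"older's inequality.
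So for finitely many $i$, and with $\E[Z(\cdot)|\calF_N]$ in place of $Z(\cdot)$, the statements are the inequalities of Harris \cite{Har60}, Pr\'ekopa \cite{Pre73}, and Ehrhard \cite{Ehr83}.
Multiply all thresholds by $e^\e$, let $N\to\infty$ by martingale convergence, and let $\e\to0$.
Finally let the number of indices increase.
\end{proof}

\subsection{One-point and short-time estimates}
Besides \eqref{e.wu}, we use three known estimates.
First, by \cite[Theorem~2.1 and Corollary~2.2]{CCR22}, as $K\to\infty$ with $T\ge\frac12$,
\begin{align}
	\label{e.CCR}
	-\log\P\big[\log\calZ(0,0;2T,0)+\tfrac T{12}\le-\lambda\big]=(1+o(1))\,T^2\Phi(\lambda/T).
\end{align}
Since $\Phi(z)\sim z^3/12$ at $0$ and $\Phi(z)\sim\frac4{15\pi}z^{5/2}$ at $\infty$, the right side is comparable to $S$.
This gives the first bound below.
The second is the upper-tail bound \cite[Theorem~1.11]{CG20a} for large $u$, and Markov's inequality for bounded $u$.
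For $a\ge C(1+u)^{1/3}$,
\begin{align}
	\label{e.tails}
	\P[\log\zeta_u\le-a]\le e^{-cS(u,a)}\quad(u\ge1),
	\qquad
	\P[\log\zeta_u\ge a]\le e^{-ca/(1+u)^{1/3}}\quad(u>0).
\end{align}
The third estimate concerns $\tilde\zeta:=\calZ/p_1$.
By \cite[Theorem~2.2 and Section~3]{AJRS}, this field extends continuously to $s=t$ with value $1$, and the suprema of $\tilde\zeta$ and $1/\tilde\zeta$ over $\{0\le s\le t\le1,\ |x|,|y|\le1\}$ have finite moments of all orders.

\begin{lem}
\label{l.tiny}
Let $T\delta\le1$ and $B:=\{0\le s<t\le\delta,\ |x|,|y|\le\sqrt{\delta/\lambda}\}$.
Then $\E[\sup_B\zeta]\le C$ and $\P[\inf_B\log\zeta\le-a]\le e^{-(a-C)/\sqrt{T\delta}}$.
\end{lem}

\begin{proof}
Let $r:=(T\delta)^{1/4}$, and let $\mathcal P_r$ be the Ornstein--Uhlenbeck operator that multiplies the $k$-th chaos by $r^k$.
By diffusive scaling, $e^{-T(t-s)/24}\zeta$ on $B$ has the law of $\mathcal P_r\tilde\zeta$ on the unit box.
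Since $\mathcal P_r$ is a Markov operator, $\mathcal P_r\inf\tilde\zeta\le\mathcal P_r\tilde\zeta\le\mathcal P_r\sup\tilde\zeta$, which gives the first claim.
Borell's reverse hypercontractivity \cite{Bor82} states that $\norm{\mathcal P_rY}_{-k}\ge\norm Y_{-1}$ for $Y>0$, $k\ge1$, and $r^2\le2/(1+k)$.
Take $Y=\inf\tilde\zeta$ and $k=r^{-2}$, and apply Markov's inequality.
\end{proof}

The next lemma is a Gaussian bound with a sharp constant.
Convexity was used to bound the lower tail of $\log\calZ$ in \cite{MF14}, and averaging over a family of paths is also the idea behind \cite[Section~3]{LT22}.

\begin{lem}
\label{l.average}
Let $t_0<\dots<t_k$ satisfy $T(t_i-t_{i-1})\le\tau\le1$, and let $m_i$ be probability measures on $\R^2$.
Put $X:=\sum_i\int\chi(t_{i-1},y;t_i,x)\,m_i(\d y\,\d x)$.
For $t\in(t_{i-1},t_i)$, let $b(t,\cdot)$ be the density at time $t$ of the mixture $\int\BB(t_{i-1},y;t_i,x)\,m_i(\d y\,\d x)$.
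Then, for $a\ge0$,
\begin{align*}
	\P\big[X\le-Ck/\lambda-a\big]\le\exp\Big(-\frac{a^2}{2\sigma^2\omega(\tau)^2\norm b_2^2}\Big),
\end{align*}
where $\omega$ is bounded on $(0,1]$ and $\omega(\tau)\to1$ as $\tau\to0$.
\end{lem}

\begin{proof}
Let $\omega(\tau):=\sup_{u\le\tau}\norm{\zeta_u}_4^2\cdot\sup_{u\le\tau}\norm{1/\zeta_u}_4$.
It has the stated properties by the third estimate above.
Define $X_N$ by replacing $\zeta$ with $\E[\zeta|\calF_N]$.
Then $X_N$ is convex in $(g_Q)_Q$, $X_N\to X$ in $L^1$, and $\E X_N\ge\E X\ge-Ck/\lambda$.

The Malliavin derivative of $\zeta(t_{i-1},y;t_i,x)$ at $(t,w)$ is $\lambda\sigma\,b_{y,x}(t,w)\,\zeta(t_{i-1},y;t,w)\,\zeta(t,w;t_i,x)$, where $b_{y,x}$ is the density of the bridge.
By independence and the H\"older and Jensen inequalities, the ratio
\begin{align*}
	\E\big[\zeta(t_{i-1},y;t,w)\,\zeta(t,w;t_i,x)\big|\calF_N\big]\big/\E\big[\zeta(t_{i-1},y;t_i,x)\big|\calF_N\big]
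\end{align*}
has $L^2$ norm at most $\omega(\tau)$.
The Bessel and Minkowski inequalities then give $\E|\nabla X_N|^2\le\sigma^2\omega(\tau)^2\norm b_2^2$.

It remains to use the inequality $P:=\P[X_N\le\E X_N-a]\le\exp(-a^2/(2\E|\nabla X_N|^2))$ for convex functions \cite{BG99}, whose proof we recall.
By Talagrand's transport inequality \cite{Tal96}, the Gaussian vector $g$ can be coupled with a copy $g'$ conditioned on this event so that $\E|g-g'|^2\le2\log(1/P)$.
By convexity, $a\le\E[X_N(g)-X_N(g')]\le(\E|\nabla X_N|^2)^{1/2}(2\log(1/P))^{1/2}$.
\end{proof}

\subsection{Supersolutions}
\label{s.super}
Call a continuous $\phi$ a \textbf{$\rho$-supersolution} if \eqref{e.A1} holds.
This condition is convex in $(\phi,\rho)$.
It is equivalent to saying that, for each $v$, the function $\phi+\int(\frac12v^2+\rho)\,\d t$ is nondecreasing along almost every line of velocity $v$.
Two facts follow.
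The maximum and the minimum of two $\rho$-supersolutions are $\rho$-supersolutions.
A $\rho$-supersolution that is constant on an open set $B$ is a $\rho\ind_{B^{\mathrm c}}$-supersolution.

For a mollifier $k$, optimizing over $v$ gives $\rho_{\phi*k}\le\rho*k$.
Hence, along any $H^1$ path $\gamma$,
\begin{align}
	\label{e.alongpath}
	\tfrac{\d}{\d t}(\phi*k)(t,\gamma(t))\ge-\tfrac12\dot\gamma^2-(\rho*k)(t,\gamma(t)).
\end{align}

\section{Uniform bounds}
\label{s.uniform}

Let $\bx:=\{(s,y;t,x):-s,t\in[2,3),\ x,y\in[0,1)\}$.
In this section we prove the following.

\begin{prop}
\label{p.uniform}
If $K\ge C$, then $\P[\inf_\bx\chi\le-C]\le e^{-S}$ and $\P[\sup_\bx\chi\ge C]\le e^{-cK}$.
\end{prop}

These bounds transfer to other sets by covering.
A $(\delta,a)$-copy of $\bx$ is its image under the scaling in \eqref{e.scaling}, followed by a translation and a shear.
On such a copy, $\chi$ has the law of $a\chi^{\delta T,a\lambda}$ on $\bx$, and $4\delta\le t-s<6\delta$.
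For $a\ge a_0$ and $R\ge1$, the set $\{s,t\in[-4,4],\ t-s\ge\delta_0,\ |x|,|y|\le R\}$ is covered by $C(\delta_0,a_0)R^2$ copies with this $a$.
Indeed, finitely many choices of time window suffice, and for each of them we take the translation and the shear from a grid.
Also, for $\delta\le2$,
\begin{align}
	\label{e.KS}
	K(\delta T,a\lambda)\ge\tfrac12aK,
	\qquad
	S(\delta T,a\lambda)\ge S\min\{a^3\delta^{-1},a^{5/2}\delta^{-1/2}\}.
\end{align}

\begin{cor}
\label{c.uniform}
Fix $\eta,\delta\in(0,1)$ and $M,R\ge1$, and let all times range over $[-4,4]$.
The following hold for large $K$.
\begin{enumerate}
\item[(a)] Let $\calU(\eta,\delta)$ be the decreasing event that $\chi\le\eta(1+|x|+|y|)$ whenever $t-s\ge\delta$.
Then $\P[\calU(a\eta,\delta)^{\mathrm c}]\le e^{-c(\eta,\delta)aK}$ for all $a\ge1$.
\item[(b)] With probability at least $1-e^{-MS}$, we have $\chi\ge-C(M,R,\delta)$ on $\{t-s\ge\delta,\ |x|,|y|\le R\}$.
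If $\delta\le\delta_0(\eta,M)$, then with the same probability $\chi\ge-\eta$ on $\{\delta\le t-s\le2\delta,\ |x|,|y|\le R\}$.
\item[(c)] $\P[\chi(0,0;1,0)\le-\eta]\le e^{-c(\eta)S}$.
\end{enumerate}
\end{cor}

\begin{proof}
For (a), cover $\{2^i\le1+|x|+|y|<2^{i+1}\}$ by copies with height scale $a\eta2^i/C$, and sum over $i\ge0$.
For the first part of (b), use a large height scale.
For the rest, use the height scale $\eta/C$ and \eqref{e.KS}.
In (b), the number of copies does not depend on $(T,\lambda)$, while $S\to\infty$.
\end{proof}

By Laplace's method, on $\calU(\eta,\delta)$, for large $\lambda$ and all $t\in[\delta,2]$,
\begin{align}
	\label{e.hupper}
	h(t,x)\le F+3\eta(1+|x|)\ \text{ for all }x,
	\qquad
	h(t,x)\le h^0(t,x)+C(R,f)\,\eta\ \text{ for }|x|\le R.
\end{align}

\begin{proof}[Proof of Proposition~\ref{p.uniform}]
We begin with the infimum, which we bound by chaining.
The semigroup property and Jensen's inequality give
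\begin{align*}
	\log Z(s,y;t,x)\ge\int_0^1\log Z(s,y;0,w)\,\d w+\int_0^1\log Z(0,w;t,x)\,\d w.
\end{align*}
By time reversal, it suffices to bound the last term below by $-C\lambda$, uniformly in $(t,x)\in[2,3)\times[0,1)$, outside an event of probability $\frac12e^{-S}$.

Let $\delta_j:=2^{-j}$ and $w_j:=\delta_j^{2/3}$, and let $J$ be the first index with $\delta_J\le\lambda^{-4}$.
Given $(t,x)$, choose $t_j\in\delta_j\Z$ with $t-t_j\in[2\delta_j,3\delta_j)$.
Then $t_0=0$ and $t_{j+1}-t_j\in(\frac12\delta_j,2\delta_j)$.
Let $I_j$ be the interval $[iw_j,(i+1)w_j)$, $i\in\Z$, that contains $x$, and let $X_j$ be the average of $\chi(t_j,\cdot\,;t_{j+1},\cdot)$ over $I_j\times I_{j+1}$.
Restrict the semigroup integral at time $t_j$ to $I_j$, and apply Jensen's inequality.
The heat kernels and the lengths $w_j$ contribute at least $-C\sum_{j\le J}(\lambda\delta_j^{1/3}+j+1)\ge-C\lambda$.
Therefore
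\begin{align}
	\label{e.chain}
	\int_0^1\log Z(0,w;t,x)\,\d w\ge\lambda\sum_{j<J}X_j+\inf_{y\in I_J}\log\zeta(t_J,y;t,x)-C\lambda.
\end{align}
We claim that, for $a\ge2$,
\begin{align}
	\label{e.Xj}
	\P\big[X_j\le-C/\lambda-a\delta_j^{1/7}\big]\le2\exp\big(-caS\delta_j^{-1/21}\big).
\end{align}
If $T(t_{j+1}-t_j)\le1$, this follows from Lemma~\ref{l.average} with $k=1$, because $b\le C/w_j$ and hence $\norm b_2^2\le C\delta_j^{1/3}$.
Otherwise \eqref{e.tails} and \eqref{e.KS} give $\P[\chi\le-a\delta_j^{1/7}]\le\exp(-caS\delta_j^{-1/7})$ for $a\ge1$, at each point of $I_j\times I_{j+1}$.
So $V:=(-\delta_j^{-1/7}\chi-1)_+$ satisfies $\E\exp(\frac c2S\delta_j^{-1/7}V)\le2$.
By Jensen's inequality the average of $V$ satisfies the same bound, and \eqref{e.Xj} follows.

As $(t,x)$ varies, $X_j$ ranges over at most $C4^j$ random variables.
Taking $a$ to be a large constant in \eqref{e.Xj}, we get $\sum_{j<J}X_j\ge-C$ for all $(t,x)$, outside an event of probability $\frac14e^{-S}$.
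For the infimum in \eqref{e.chain}, apply Lemma~\ref{l.tiny} with $\delta=3\delta_J$ to at most $C\lambda^8$ translated boxes.
This is allowed because $3T\delta_J\le1$ and $w_J\le\sqrt{\delta_J/\lambda}$.
The infimum is then at least $-\lambda$, outside an event of probability $C\lambda^8e^{-c\lambda^{1/2}S}\le\frac14e^{-S}$.

We turn to the supremum.
Let $\delta_*:=\lambda^{-4}$.
Outside an event of probability $e^{-cK}$, for all $x,y\in\R$ and all times in $[-4,4]$,
\begin{align*}
	\chi\ge-C(1+|x|+|y|)\ \text{ if }t-s\ge1,
	\qquad
	\chi\le1+|x|+|y|\ \text{ if }t-s=\delta_*.
\end{align*}
The first bound follows from the part already proved, by covering as in Corollary~\ref{c.uniform}(a).
For the second, cover $\{R\le1+|x|+|y|<2R\}$ by $(2\lambda R)^C$ translated and sheared boxes from Lemma~\ref{l.tiny}.
On each box the bound fails with probability at most $Ce^{-\lambda R}$, and we sum over dyadic $R$.

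Take $(s,y;t,x)\in\bx$ and $r:=t-\delta_*$.
The kernel $p_\lambda(\delta_*,x-w)$ decays in $w$ much faster than $p_\lambda(4-r,w)$.
So the two bounds give $Z(r,w;t,x)\le e^{C\lambda}Z(r,w;4,0)$ for all $w\in\R$.
Integrating against $Z(s,y;r,w)\,\d w$ yields $Z(s,y;t,x)\le e^{C\lambda}Z(s,y;4,0)$.
The same argument at the other end gives $Z(s,y;4,0)\le e^{C\lambda}Z(-4,0;4,0)$.
The second bound in \eqref{e.tails} completes the proof.
\end{proof}

\section{Lower bound}
\label{s.lower}

By Lemma~\ref{l.gauss}(b), the nondecreasing function $\Lambda^{T,\lambda}(L,\cdot)$ is convex.
We say that a sequence with $K\to\infty$ \textbf{has cost} $\cost:\R\to[0,\infty)$ if, for some infinite set $\calJ\subset\mathbb N$ and all $\rho\in\R$,
\begin{align}
	\label{e.hascost}
	\lim_{\calJ\ni L\to\infty}\ \limsup_{n\to\infty}\big|\Lambda^{T_n/L^3,\,\lambda_n/L^3}(L,\rho)-\cost(\rho)\big|=0.
\end{align}
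Such an $\cost$ is convex, hence continuous, and by monotonicity the convergence is locally uniform in $\rho$.
By Corollary~\ref{c.uniform}(a), it vanishes on $(-\infty,0]$.
Costs will be constructed in Section~\ref{s.cost}.
The goal of this section is the following.

\begin{prop}
\label{p.lower}
If a sequence has cost $\cost$, then $\limsup(-\frac1S\log\P[A])\le I(\cost)<\infty$.
\end{prop}

\subsection{Gluing cells}

\begin{lem}
\label{l.glue}
For $M\ge1$ there is $D=D(M)$ with the following property.
Let $\psi\in C^2([t_-,t_+]\times\R)$ have bounded first and second derivatives, with $|\partial_x\psi|,|\rho_\psi|\le M$.
Let $W$ be a compact interval, $\beta\in(0,1)$, and $L\ge4D$.
Assume $\delta\le c(\psi,\beta)/L^2$ and $K(\delta T,\delta\lambda)\ge C(L,M,\beta)$.
Then there is a decreasing event $\mathcal E$ on which
\begin{align}
	\label{e.onestep}
	\int_\R Z(s,y;s+\delta,x)\,e^{\lambda\psi(s,y)}\,\d y\le e^{\lambda\psi(s+\delta,x)}
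	\quad\text{for all }x\in W\text{ and }s\in\{t_+-\delta,t_+-2\delta,\dots\}\cap[t_-,t_+],
\end{align}
and
\begin{align}
	\label{e.gluecost}
	-\frac1S\log\P[\mathcal E]\le\delta^2L\sum_\pt\Big(\Lambda^{\delta T,\delta\lambda}\big(L,\rho_\psi(\pt)+\beta\big)+\frac1L\Big).
\end{align}
The sum is over $\pt=(s,x_0)$, with $s$ as in \eqref{e.onestep} and $x_0\in(L-2D)\delta\Z$ within distance $L\delta$ of $W$.
\end{lem}

\begin{proof}
For each $\pt$, use \eqref{e.cell} with $\Gamma$ based at $\pt$ and $\psi^\sharp$ the tangent plane of $\psi$ at $\pt$.
Write $\rho:=\rho_\psi(\pt)$ and $\tilde\psi:=\delta^{-1}(\psi-\psi^\sharp)\circ\Gamma$.
Then $|\tilde\psi|\le C(\psi)\delta L^2\le\beta/4$ on $[0,1]\times[0,L]$, and $\tilde\psi(0,\cdot)$ is $2M$-Lipschitz.
Let $\mathcal E_\pt$ be the event that $Z'$ satisfies $E(L,\rho+\beta)$ and that
\begin{align*}
	\HH'(0,y;1,x)\le1-\tfrac14(x-y)^2\quad\text{for all }x\in[0,L],\ y\in\R.
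\end{align*}
The second condition is decreasing, and has probability at least $\frac12$ by Corollary~\ref{c.uniform}(a).
On $\mathcal E_\pt$, for $x\in[D-M,L-D+M]$,
\begin{align*}
	\int_\R Z'(0,y;1,x)\,e^{\lambda'(\rho+\tilde\psi(0,y)-\tilde\psi(1,x))}\d y
	\le\sqrt{\lambda'}\Big(Le^{-\lambda'\beta/2}+\int_{|r|\ge D-M}e^{\lambda'(2+M+2M|r|-r^2/4)}\d r\Big).
\end{align*}
The right side is at most $1$ when $D(M)$ and then $\lambda'$ are large.
By \eqref{e.cell} and $|\theta|\le M$, this is \eqref{e.onestep} on the interval $x_0+\delta[D,L-D]$.
These intervals cover $W$.
Take $\mathcal E:=\bigcap_\pt\mathcal E_\pt$.
The bound \eqref{e.gluecost} follows from Lemma~\ref{l.gauss}(a) and $S(\delta T,\delta\lambda)=\delta^2S\ge1$.
\end{proof}

We will use \eqref{e.onestep} as a maximum principle.
Suppose that $e^{\lambda u}$ evolves by the kernel $Z$, that $u\le\psi$ at the first grid time, and that $u\le\psi$ outside $W$ at all grid times.
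Then, on $\mathcal E$, induction gives $u(t_+,\cdot)\le\psi(t_+,\cdot)$.

\begin{cor}
\label{c.subadd}
Fix $\rho\ge0$, $\beta\in(0,1)$, $L\ge1$, and $L'\ge C(\rho)$.
Take a sequence with $K\to\infty$, and $\delta=\delta_n\le c(\rho,\beta)/L'^2$ with $K(\delta T,\delta\lambda)\ge C(L',\rho,\beta)$. Then
\begin{align*}
	\limsup_{n\to\infty}\Lambda^{T,\lambda}(L,\rho-\beta)
	\le\Big(1+\frac{C(\rho)}L\Big)\Big(1+\frac{C(\rho)}{L'}\Big)\Big(\limsup_{n\to\infty}\Lambda^{\delta T,\delta\lambda}(L',\rho+\beta)+\frac1{L'}\Big).
\end{align*}
In particular, every cost is positive on $(0,\infty)$.
\end{cor}

\begin{proof}
Choose $t_0\in(0,1)$ with $\rho t_0\le\beta/4$.
Apply Lemma~\ref{l.glue}, with $L'$ in place of $L$, to $\psi:=\beta/2-\rho t$ on $[t_0/2,1]\times\R$ and $W:=[-2\sqrt\rho,L+2\sqrt\rho]$.
For $y\in[0,L]$ let $u(t,x):=\lambda^{-1}\log Z(0,y;t,x)$.
On $\calU(\eta,t_0/2)$, with $\eta$ small and $\lambda$ large, $u\le\beta/4-(x-y)^2/4$ for $t\in[t_0/2,1]$.
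Hence $u\le\psi$ for $t\le t_0$, and also outside $W$.
The maximum principle gives $\mathcal E\cap\calU\subset E(L,\rho-\beta)$.
The inequality now follows from Lemma~\ref{l.gauss}(a) and \eqref{e.gluecost}.

For the last claim, take $L=1$, $\beta<\rho$, and $\delta=L'^{-3}$, and let $L'\to\infty$ in $\calJ$.
The left side is positive by Corollary~\ref{c.uniform}(c), so $\cost(\rho+\beta)>0$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.lower}}
Let $g(t,x):=|x|+t/2-2$, which is a $0$-supersolution with $g(2,0)=-1$, and let $C_1:=|F|/2+2$.
The function $\min\{F,\max\{F-C_1t,g\}\}$ is admissible with $\rho=C_1\ind_{\{|x|\le|F|+2\}}$.
So $I(\cost)<\infty$.

Now take any admissible $(\phi,\rho)$.
Replacing $\phi$ by $\min\{\phi,F\}$, we may assume $\phi\le F$.
For $\kappa\in(0,\frac12)$, put
\begin{align*}
	\bar\phi:=(1-\kappa)\max\{\phi,g\}+\kappa(F+1-C_1t),
	\qquad
	\bar\rho:=(1-\kappa)\rho+\kappa C_1.
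\end{align*}
Then $\bar\phi$ is a $\bar\rho$-supersolution, $\bar\phi(2,0)\le-1-\kappa$, and $\bar\phi$ is affine for large positive and for large negative $x$.
There is $R=R(F)$ such that $\bar\phi\ge F+1+|x|/4$ for $|x|\ge R$.
By \eqref{e.A2} and $h^0\le F$, there is $t_0>0$ such that $\bar\phi\ge h^0+\kappa/2$ on $(0,t_0]\times[-R,R]$.

Let $\psi:=\bar\phi*k$, where the mollifier $k$ averages over earlier times and is so narrow that $|\psi-\bar\phi|\le\kappa/4$ on $[t_0/2,2]\times\R$.
Then $\psi$ has bounded derivatives there, and $\psi(2,0)\le-1$.
Since $\rho_\psi\le\bar\rho*k$, Jensen's inequality gives
\begin{align}
	\label{e.recovery}
	\int_{t_0/2}^2\int_{-R}^R\cost(\rho_\psi)\le\iint\cost(\rho)+C(F)\,\cost(C_1)\,\kappa.
\end{align}
By \eqref{e.hupper}, on $\calU(\eta,t_0/2)$ with small $\eta$, we have $h\le\psi$ for $t\in[t_0/2,t_0]$, and also for $t\ge t_0/2$ and $|x|\ge R$.
Apply Lemma~\ref{l.glue} with $W=[-R,R]$, $L\in\calJ$, and $\delta=L^{-3}$.
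The maximum principle gives $\mathcal E\cap\calU\subset A$, so $\P[A]\ge\P[\mathcal E]\,\P[\calU]$.
Let $n\to\infty$, then $L\to\infty$, then $\beta\to0$.
The right side of \eqref{e.gluecost} is a Riemann sum, and by \eqref{e.hascost} it converges to the left side of \eqref{e.recovery}.
Letting $\kappa\to0$ completes the proof.
\qed

\section{Upper bound}
\label{s.upper}

We equip $C((0,2]\times\R)$ with the topology of locally uniform convergence, and prove a local upper bound.

\begin{prop}
\label{p.upper}
Suppose that a sequence has cost $\cost$, with $\cost(\rho)/\rho\to\infty$ as $\rho\to\infty$.
Let $\phi\in C((0,2]\times\R)$ and $I'<\infty$ be such that $\limsup\frac1S\log\P[h\in O]\ge-I'$ for every neighborhood $O$ of $\phi$.
Then $\phi$ is a $\rho$-supersolution for some $\rho\ge0$ with $\iint\cost(\rho)\le I'$.
\end{prop}

\subsection{Localization}
To gain independence, we compare $E(L,\rho)$ with an event that depends only on the noise in a rectangle.
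Given $L$, $D$, and $\e$, let
\begin{align}
	\label{e.pi}
	\pi:=\iint_{[-1,L+1]^2}p_\lambda(1-2\e,x-y)\,\BB(\e,y;1-\e,x)\,\d y\,\d x.
\end{align}
Let $\pi^{\mathrm{in}}$ be its restriction to the paths that stay in $[-D,L+D]$, and let $Y:=Z(\pi^{\mathrm{in}})$.

\begin{lem}
\label{l.local}
For $M\ge1$ there are $D=D(M)$ and $\e_0=\e_0(M)$ with the following property.
Fix $L\ge1$, $\e\in(0,\e_0]$, and $\beta\in(0,1)$.
Then $\P[Y\le e^{\lambda\beta}]\to1$ as $K\to\infty$, and for large $K$,
\begin{align*}
	\P[Y\le e^{-\lambda\rho}]\le2\,\P[E(L,\rho-\beta)]\quad\text{for all }|\rho|\le M.
\end{align*}
\end{lem}

\begin{proof}
Let $V:=Z(\pi)=\iint_{[-1,L+1]^2}Z(\e,y;1-\e,x)\,\d y\,\d x\ge Y$.
Corollary~\ref{c.uniform}(a) gives $\P[V>e^{\lambda a}]\le e^{-caK}$ for $a\ge\beta$, with $c=c(L,\beta)$.
This proves the first claim.

Next we show that the decreasing event $\{V-Y\le e^{-\lambda(M+1)}\}$ has probability tending to $1$.
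Expand the difference between a path and its chord as $\sum_{j\ge0}\sum_{i<2^j}B_{ji}\,e_{ji}$, where $e_{ji}$ are the Schauder functions on $[\e,1-\e]$ with $\norm{\dot e_{ji}}_2=1$.
They satisfy $\norm{e_{ji}}_\infty\le2^{-j/2}$, and have disjoint supports for each $j$.
Since $\sum_j2^{-j/4}<7$, a path that leaves $[-D,L+D]$ has $\pm B_{ji}\ge a_j:=\frac17(D-1)2^{j/4}$ for some $j$, $i$, and sign.
Now
\begin{align*}
	\ind_{\{\pm B_{ji}\ge a_j\}}\le e^{-\lambda a_j^2/2}\cdot e^{\pm\lambda a_jB_{ji}-\lambda a_j^2/2},
\end{align*}
and the last factor is the Cameron--Martin density of the shift by $\pm a_je_{ji}$.
Hence $V-Y\le\sum e^{-\lambda a_j^2/2}V_{j,i,\pm}$, where each $V_{j,i,\pm}$ has the law of $V$.
By the tail bound on $V$, with probability tending to $1$ we have $V_{j,i,\pm}\le e^{\lambda a_j^2/4}$ for all indices.
Then $V-Y\le\sum_j2^{j+1}e^{-\lambda a_j^2/4}\le e^{-\lambda(M+1)}$, provided $D(M)$ is large.

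Finally, for $x,y\in[0,L]$, apply the semigroup property to $Z(0,y;1,x)$ at the times $\e$ and $1-\e$, and work on $\calU(\beta/(100L),\e)$.
The part of the integral with both intermediate points in $[-1,L+1]$ is at most $e^{\lambda\beta/2}V$.
In the remaining part the path travels a distance at least $1$ in time $\e$, so this part is at most $e^{-\lambda(M+1)}$ when $\e_0(M)$ is small.
Thus $E(L,\rho-\beta)$ contains the intersection of $\{Y\le e^{-\lambda\rho}\}$ with a decreasing event of probability at least $\frac12$.
Lemma~\ref{l.gauss}(a) finishes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{p.upper}}
Fix a compact rectangle $\Omega\subset(0,2)\times\R$ and a narrow mollifier $k$, and let $\psi:=\phi*k$.
The main step is to show that
\begin{align}
	\label{e.mollified}
	\int_\Omega\cost(\rho_\psi)\le I'.
\end{align}
Let $M$ bound $|\partial_x\psi|$ and $|\rho_\psi|+1$ on $\Omega$, and take $D$ and $\e_0$ from Lemma~\ref{l.local}.
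Fix $\beta\in(0,1)$, $\e\le\min\{\e_0,\beta/(8M)\}$, a large $L\in\calJ$, and $\delta:=L^{-3}$.

For $\pt\in\Omega$ in the lattice $\delta\Z\times(L+2D+2M+1)\delta\Z$, let $\Gamma_\pt$ be the map in \eqref{e.cell} based at $\pt$, with $\theta=\partial_x\psi(\pt)$.
Keep those $\pt$ whose cell $\Gamma_\pt([\e,1-\e]\times[-D,L+D])$ lies in $\Omega$.
These cells are disjoint.
Define $\pi_\pt$ as in \eqref{e.pi}, using the segments $\Gamma_\pt(\{\e\}\times[-1,L+1])$ and $\Gamma_\pt(\{1-\e\}\times[-1,L+1])$, and restrict it to the paths that stay in the cell.
For a continuous function $u$, put
\begin{align*}
	X_\pt(u):=Z\big(e^{\lambda u(\text{starting point})-\lambda u(\text{end point})}\,\pi_\pt\big).
\end{align*}
For fixed $u$, these variables are independent.

Let $\eta:=\beta\delta/16$, and let $O$ be the set of functions within $\eta$ of $\phi$ on $\Omega-\operatorname{supp}k$.
The semigroup property gives $\int Z(s,y;t,x)e^{\lambda h(s,y)}\d y=e^{\lambda h(t,x)}$.
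So on $\{h\in O\}$ we have $X_\pt(\phi)\le e^{2\lambda\eta}$ for all $\pt$, and the same holds when all the cells are translated by a vector in $-\operatorname{supp}k$.
By translation invariance of the noise,
\begin{align}
	\label{e.translate}
	\P\big[X_\pt(u)\le e^{2\lambda\eta}\ \forall\pt\big]\ge\P[h\in O]
\end{align}
for each $u=\phi(\cdot-\mathbf v)$ with $\mathbf v\in\operatorname{supp}k$.
By Lemma~\ref{l.gauss}(b), the bound \eqref{e.translate} extends to finite convex combinations of these $u$.
One such combination is within $\eta$ of $\psi$ on $\Omega$.
Using independence, we obtain
\begin{align*}
	\P[h\in O]\le\prod_\pt\P\big[X_\pt(\psi)\le e^{4\lambda\eta}\big].
\end{align*}
The change of variables \eqref{e.cell} and Taylor's formula give
\begin{align*}
	X_\pt(\psi)\ge\delta\,Y'\exp\big(\lambda'((1-2\e)\rho_\psi(\pt)-C(\psi)\delta L^2)\big),
\end{align*}
where $Y'$ has the law of $Y$ with parameters $(\delta T,\delta\lambda)$.
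So for large $L$ and then large $n$, the event $X_\pt(\psi)\le e^{4\lambda\eta}$ implies $Y'\le e^{-\lambda'(\rho_\psi(\pt)-\beta)}$.
Lemma~\ref{l.local} now yields
\begin{align*}
	I'\ge\delta^2L\sum_\pt\liminf_{n\to\infty}\Lambda^{\delta T,\delta\lambda}\big(L,\rho_\psi(\pt)-2\beta\big).
\end{align*}
Letting $L\to\infty$ in $\calJ$ and then $\beta\to0$ proves \eqref{e.mollified}.

Now let $k$ shrink to a point mass.
By \eqref{e.mollified} and the growth of $\cost$, the functions $(\rho_{\phi*k})_+$ are uniformly integrable on every $\Omega$.
Along a subsequence they converge weakly in $L^1_{\mathrm{loc}}$ to some $\rho\ge0$.
The linear inequalities \eqref{e.A1} pass to the limit, and $\iint\cost(\rho)\le I'$ by convexity.
\qed

\section{The limit shape}
\label{s.shape}

Call $\cost$ \textbf{regular} if it is strictly convex on $[0,\infty)$ and $\cost(\rho)/\rho\to\infty$.

\begin{prop}
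\label{p.shape}
Suppose that a sequence has a regular cost $\cost$.
Then the problem \eqref{e.problem} has a smallest minimizer $\phi$, and $-\frac1S\log\P[A]\to I(\cost)$.
Conditioned on $A$, we have $h\to\phi$ locally uniformly in probability.
\end{prop}

Write $\nu:=\P[\,\cdot\,|A]$.
By Lemma~\ref{l.gauss}(a), $\nu[\calU(\eta,\delta)]\ge\P[\calU(\eta,\delta)]\to1$.
By Proposition~\ref{p.lower}, $\P[A]\ge e^{-MS}$ for some $M$.
Hence the bounds of Corollary~\ref{c.uniform}(b), used with $M+1$, also hold with $\nu$-probability tending to $1$.

\subsection{Tightness}
Fix $\Omega=[t_0,2]\times[-R,R]$ and $\e>0$, and let $\delta$ be small.
With $\nu$-probability tending to $1$, the following hold.
We have $h\ge-C_0$ on $\Omega$, with $C_0$ independent of $\e$ and $\delta$.
We have $h(s,y)\le F+1+|y|$ for $s\in[t_0/2,2]$.
For $t-s\in[\delta,2\delta]$, we have $\chi\le1+|x|+|y|$ everywhere, and $|\chi|\le\e$ when $|x|,|y|\le R+1$.

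Take $(t,x)\in\Omega$ and $s\in\delta\Z$ with $t-s\in[\delta,2\delta]$.
In $e^{\lambda h(t,x)}=\int Z(s,y;t,x)e^{\lambda h(s,y)}\d y$, the region $|y|>R+1$ contributes at most $e^{-\lambda(C_0+1)}$, because $\delta$ is small.
Therefore, for large $\lambda$,
\begin{align*}
	\Big|h(t,x)-\frac1\lambda\log\int_{|y|\le R+1}\exp\Big(\lambda h(s,y)-\frac{\lambda(x-y)^2}{2(t-s)}\Big)\d y\Big|\le2\e.
\end{align*}
The second function is Lipschitz on $[s+\delta,s+2\delta]\times[-R,R]$, with a constant that depends only on $\delta$ and $R$.
By the Arzel\`a--Ascoli criterion, the laws of $h$ under $\nu$ are tight.

\subsection{Limits are minimizers}
Pass to a subsequence along which these laws converge and $-\frac1S\log\P[A]\to I'\le I(\cost)$.
Almost every $\phi$ under the limit law satisfies \eqref{e.A3}.
It satisfies \eqref{e.A2}, by the second part of Corollary~\ref{c.uniform}(b) and Laplace's method.
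Using the semigroup property on $\calU(\eta,\delta)$ together with \eqref{e.hupper}, and letting $\eta\to0$, we also get
\begin{align}
	\label{e.sub}
	\phi\le h^0,
	\qquad
	\phi(t,x)\le\sup_y\Big\{\phi(s,y)-\frac{(x-y)^2}{2(t-s)}\Big\}\quad\text{for }0<s<t\le2.
\end{align}
Almost every $\phi$ also lies in the support of the limit law.
Then $\liminf\nu[h\in O]>0$ for each neighborhood $O$ of $\phi$, and $\P[h\in O]\ge\nu[h\in O]\,\P[A]$.
Proposition~\ref{p.upper} provides $\rho$ such that $(\phi,\rho)$ is admissible and $\iint\cost(\rho)\le I'$.
Hence $I'=I(\cost)$, and $(\phi,\rho)$ is a minimizer.

\subsection{Uniqueness}
The following lemma shows that such a $\phi$ is the smallest minimizer.
This determines $\phi$, and completes the proof of Proposition~\ref{p.shape}.

\begin{lem}
Let $\cost$ be a regular cost, and let $(\phi_1,\rho_1)$ and $(\phi_2,\rho_2)$ be minimizers.
If $\phi_2$ satisfies \eqref{e.sub}, then $\phi_2\le\phi_1$.
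\end{lem}

\begin{proof}
The admissible pairs form a convex set, so strict convexity gives $\rho_1=\rho_2=:\rho$.
It suffices to show that the open set $U:=\{\phi_1<\phi_2\}\cap\{t<2\}$ is empty.

We first claim that $\rho=0$ almost everywhere on $U$.
Given a point of $U$, choose a constant $a$ strictly between the values of $\phi_1$ and $\phi_2$ there.
The function $\min\{\phi_2,\max\{\phi_1,a\}\}$ lies between $\min\{\phi_1,\phi_2\}$ and $\phi_2$, so it satisfies \eqref{e.A2} and \eqref{e.A3}.
It equals $a$ on a ball $B$ around the point.
By Section~\ref{s.super}, it is admissible with $\rho\ind_{B^{\mathrm c}}$.
Minimality forces $\rho=0$ on $B$.

Now suppose that $c_0:=(\phi_2-\phi_1)(t,x)>0$ for some $t<2$.
Fix $t_*\in(0,t)$, and divide $[t_*,t]$ into $N$ steps of length $\tau$.
Starting from $x_0:=x$, go backward in time, each time choosing a maximizer in \eqref{e.sub}.
This gives points $\pt_i=(t-i\tau,x_i)$ with
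\begin{align*}
	\phi_2(\pt_i)\le\phi_2(\pt_{i+1})-(x_{i+1}-x_i)^2/(2\tau).
\end{align*}
Summing gives $\sum_i(x_{i+1}-x_i)^2/(2\tau)\le F-\phi_2(t,x)$.
So the steps are $O(\sqrt\tau)$, and $|x_i|\le R$ with $R$ independent of $N$ and $t_*$.

Take $N$ large.
By uniform continuity, if $(\phi_2-\phi_1)(\pt_i)\ge c_0$, then the segment from $\pt_{i+1}$ to $\pt_i$ lies in $U$.
There $\rho=0$, and \eqref{e.alongpath} gives $\phi_1(\pt_i)\ge\phi_1(\pt_{i+1})-(x_{i+1}-x_i)^2/(2\tau)$.
Hence $(\phi_2-\phi_1)(\pt_{i+1})\ge c_0$.
By induction, $\phi_1(t_*,x_N)\le h^0(t_*,x_N)-c_0$.
Letting $t_*\to0$ contradicts \eqref{e.A2}.
\end{proof}

\section{The local cost}
\label{s.cost}

Theorem~\ref{t.main} follows from Proposition~\ref{p.shape} and the next proposition, since the limits do not depend on the subsequence.

\begin{prop}
\label{p.cost}
For $z\in[0,\infty]$, the function $\cost_z$ is regular, and every sequence in the regime $z$ has a subsequence with cost $\cost_z$.
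\end{prop}

For fixed $L$, the sequence $(T_n/L^3,\lambda_n/L^3)$ is again in the regime $z$.
Suppose that, for every $\rho$, the quantity $\limsup_n\Lambda^{T,\lambda}(L,\rho)$ is bounded uniformly over $L\ge1$ and over all sequences in the regime.
Then a diagonal argument over integer $L$ and rational $\rho$, together with convexity and monotonicity in $\rho$, produces a subsequence that has a cost.
In each case below we prove such a bound and then identify the cost.

\subsection{The case $z=\infty$}
We start with an upper bound that is valid for all $z>0$.
Let $\rho>0$, take $Y$ from Lemma~\ref{l.local} with $M=\rho+1$, and put $r:=(\rho+2\beta)/(1-2\e)$.
Shift the noise by $-r/\sigma$ on $[\e,1-\e]\times[-D,L+D]$.
Under the shifted law, $Y\le e^{-\lambda(\rho+\beta)}$ with probability tending to $1$.
The relative entropy of the shifted law is at most $\frac12\sigma^{-2}r^2(L+2D)$, and $\sigma^{-2}/S\to\max\{1,z^{-1/2}\}$.
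Apply the entropy inequality and Lemma~\ref{l.local}, and let $\beta,\e\to0$. This gives
\begin{align}
	\label{e.CM}
	\limsup_{n\to\infty}\Lambda^{T,\lambda}(L,\rho)\le\max\{1,z^{-1/2}\}\,\frac{\rho^2}2\Big(1+\frac{2D}L\Big).
\end{align}

Now let $z=\infty$, so that $S=\sigma^{-2}$ for large $n$.
Fix $\tau\in(0,1)$, and put $k:=\lceil T/\tau\rceil=o(\lambda)$ and $t_i:=i/k$.
By the semigroup property, $\zeta(0,y;1,y)$ is the average of $\prod_i\zeta(t_{i-1},\gamma(t_{i-1});t_i,\gamma(t_i))$ over $\gamma\sim\BB(0,y;1,y)$.
Apply Jensen's inequality, and average over $y\in[0,L]$.
This gives $\frac1L\int_0^L\chi(0,y;1,y)\,\d y\ge X$, where $X$ is as in Lemma~\ref{l.average} and $b(t,\cdot)$ is a Gaussian convolution of $\frac1L\ind_{[0,L]}$.
Thus $\norm b_2^2\le1/L$, and $X\le-\rho$ on $E(L,\rho)$.
Lemma~\ref{l.average} gives $\liminf_n\Lambda^{T,\lambda}(L,\rho)\ge\rho^2/(2\omega(\tau)^2)$.
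Letting $\tau\to0$ and comparing with \eqref{e.CM}, we find that the cost is $\cost_\infty$.

\subsection{The case $0<z<\infty$}
By \eqref{e.CM}, some subsequence has a cost $\cost$.
In unscaled variables,
\begin{align}
	\label{e.unscaled}
	LS\,\Lambda^{T,\lambda}(L,\rho)=-\log\P\Big[\log\big(\sqrt{2\pi T}\,\calZ(0,y;T,x)\big)+\tfrac T{24}\le-\rho\lambda\ \ \forall x,y\in[0,L\sqrt{\lambda T}]\Big].
\end{align}
The right side is nondecreasing in $\rho\lambda$ and in $L\sqrt{\lambda T}$.
So, whenever $\lambda/T\to z$, with $T$ fixed or not,
\begin{align*}
	(1-o(1))\tfrac{L-1}L\Lambda^{T,zT}(L-1,\rho-\beta)\le\Lambda^{T,\lambda}(L,\rho)\le(1+o(1))\tfrac{L+1}L\Lambda^{T,zT}(L+1,\rho+\beta).
\end{align*}
The left inequality gives $\cost(\rho)\ge\cost_z(\rho-\beta)$.
For the converse, apply Corollary~\ref{c.subadd} to the sequences in \eqref{e.hascost}, choosing $\delta$ so that the cells have time parameter equal to a large fixed $u$.
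Together with the right inequality, this gives
\begin{align*}
	\cost(\rho-\beta)\le\big(1+C(\rho)/L'\big)\big(\Lambda^{u,zu}(L'+1,\rho+2\beta)+1/L'\big).
\end{align*}
Taking the lower limits in $u$ and then in $L'$ gives $\cost(\rho-\beta)\le\cost_z(\rho+2\beta)$.
Since $\cost$ is continuous, $\cost=\cost_z$.

It remains to prove regularity.
By Lemma~\ref{l.gauss}(c), the function $\rho\mapsto-\mathsf N^{-1}(\exp(-LS\Lambda^{T,\lambda}(L,\rho)))$ is convex.
We have $-\mathsf N^{-1}(e^{-y})\sim\sqrt{2y}$ as $y\to\infty$, and $\cost_z>0$ on $(0,\infty)$ by Corollary~\ref{c.subadd}.
Dividing by $\sqrt{2LS}$ and passing to the limit in \eqref{e.hascost} shows that $\sqrt{\cost_z}$ is convex on $[0,\infty)$.
It vanishes only at $0$, so it is strictly increasing and grows at least linearly.
Hence its square is strictly convex and grows at least quadratically.

\subsection{The case $z=0$}
For $\kappa>0$, put
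\begin{align*}
	\Lambda_\kappa(L,\rho):=-\frac1{L\kappa^3}\log\P\big[\DL(0,y;1,x)\le-\rho\kappa\ \ \forall x,y\in[0,L\sqrt\kappa]\big].
\end{align*}
We have $S(u,\kappa u^{1/3})=\kappa^3$ for large $u$.
By \eqref{e.wu}, \eqref{e.unscaled}, and the portmanteau theorem,
\begin{align}
	\label{e.portmanteau}
	\Lambda_\kappa(L,\rho)\le\liminf_{u\to\infty}\Lambda^{u,\kappa u^{1/3}}(L,\rho)\le\limsup_{u\to\infty}\Lambda^{u,\kappa u^{1/3}}(L,\rho)\le\Lambda_\kappa(L,\rho+\beta).
\end{align}
These quantities are finite.
Indeed, $\DL$ is continuous, and $\DL(0,0;1,0)$ has a rescaled Tracy--Widom law, which is unbounded below.
So, with probability bounded away from $0$ as $u\to\infty$, we have $\chi(0,\cdot\,;1,\cdot)\le-\rho$ on some small fixed square.
We then cover $[0,L]^2$ by finitely many translates of this square, and use the symmetries and Lemma~\ref{l.gauss}(a).

For $\rho>0$ we have the exact identity $\Lambda_\kappa(L,\rho)=\rho^{5/2}\Lambda_{\rho\kappa}(L/\sqrt\rho,1)$.
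Hence, for some $c_*\in[0,\infty]$,
\begin{align*}
	\liminf_{L\to\infty}\,\liminf_{\kappa\to\infty}\Lambda_\kappa(L,\rho)=c_*\rho^{5/2}\qquad\text{for all }\rho>0.
\end{align*}

Take any sequence in the regime $0$, and apply Corollary~\ref{c.subadd} with $\delta:=(\kappa T^{1/3}/\lambda)^{3/2}$, for a large fixed $\kappa$.
Then $\delta\to0$, $\delta T\to\infty$, and $\delta\lambda=\kappa(\delta T)^{1/3}$.
By \eqref{e.portmanteau},
\begin{align*}
	\limsup_{n\to\infty}\Lambda^{T,\lambda}(L,\rho-\beta)\le\Big(1+\frac{C(\rho)}L\Big)\Big(1+\frac{C(\rho)}{L'}\Big)\Big(\Lambda_\kappa(L',\rho+2\beta)+\frac1{L'}\Big).
\end{align*}
So costs exist along subsequences, and every cost in this regime satisfies
\begin{align}
	\label{e.costupper}
	\cost(\rho)\le c_*\rho^{5/2}\qquad\text{for all }\rho>0.
\end{align}

Next we find $c_*$, using one special sequence.
Let $\lambda_n:=nT_n^{1/3}$.
By \eqref{e.portmanteau}, we can let $T_n$ grow so fast that $\lambda_n/T_n\to0$ and
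\begin{align*}
	\Lambda^{T_n/L^3,\,\lambda_n/L^3}(L,\rho)\ge\Lambda_{n/L^2}(L,\rho)-1/n
\end{align*}
for all integers $L\le n$ and the first $n$ rationals $\rho$ in a fixed enumeration.
A cost of a subsequence is then at least $c_*\rho_+^{5/2}$, so it equals $c_*\rho_+^{5/2}$.
In particular $0<c_*<\infty$, and this cost is regular.
Apply Proposition~\ref{p.shape} with the delta initial condition, and compare with \eqref{e.CCR}.
The term $\frac12\log(\lambda T)=o(\lambda)$ coming from \eqref{e.Z} does not affect the comparison.
By Appendix~\ref{s.explicit}, we get
\begin{align*}
	\frac1{12}=c_*\iint\rho_0^{5/2}=c_*\,\frac{5\pi}{48\sqrt6},
	\qquad\text{that is,}\qquad
	c_*=\frac{4\sqrt6}{5\pi}.
\end{align*}

Finally, let $\cost$ be the cost of an arbitrary sequence in the regime $0$.
By \eqref{e.CCR}, Proposition~\ref{p.lower}, and \eqref{e.costupper},
\begin{align*}
	\frac1{12}\le\iint\cost(\rho_0)\le c_*\iint\rho_0^{5/2}=\frac1{12}.
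\end{align*}
So $\cost(\rho_0)=c_*\rho_0^{5/2}$ on $(0,2)\times\R$, by continuity.
Since $\rho_0$ takes every value in $[0,\infty)$, we conclude that $\cost=\cost_0$.
This completes the proof of Proposition~\ref{p.cost}, and of Theorem~\ref{t.main}.
\qed

\section{Proofs of the corollaries}
\label{s.cor}

Throughout this section, $h$ and $A$ refer to the delta initial condition.

\begin{proof}[Proof of Corollary~\ref{c.DL}]
Fix $\delta>0$ and a sequence $\kappa_n\to\infty$.
Let $O$ be the open set of functions that differ from $\phi_0$ by more than $\delta$ somewhere on $[\delta,2]\times[-\delta^{-1},\delta^{-1}]$.
For $\lambda=\kappa_nT^{1/3}$ and $T\to\infty$, by \eqref{e.wu}, $h$ converges in law to $h_n(t,x):=\kappa_n^{-1}\DL(0,0;t,\sqrt{\kappa_n}\,x)$.
The law of $h_n(2,0)$ has full support and no atoms.
So we can choose $T_n$ so large that $\lambda_n/T_n\to0$ and
\begin{align*}
	\P[h_n\in O\,|\,h_n(2,0)\le-1]\le\P[h\in O\,|\,A]+1/n.
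\end{align*}
The right side tends to $0$ by Theorem~\ref{t.main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.flat}]
We may assume that the sequence is in some regime $z$.
Put $G(T,\lambda):=T^2\Phi(\lambda/T)$.
Then $-\log\P[A]\sim G(T,\lambda)$, by \eqref{e.CCR} if $z<\infty$, and by Theorems~\ref{t.main} and~\ref{t.explicit} if $z=\infty$.
The variables $V_-:=\int Z(0,0;1,w)\,\d w$ and $V_+:=\int Z(1,w;2,0)\,\d w$ are independent, and each has the law of $e^{T/24}\int\calZ(0,y;T,0)\,\d y$.
Write $P(a):=\P[V_\pm\le e^{-a\lambda}]$, and fix a small $\e>0$.

The measure $\nu=\P[\,\cdot\,|A]$ is invariant under $t\mapsto2-t$.
By Theorem~\ref{t.main}, both $\frac1\lambda\log Z(0,0;1,w)$ and $\frac1\lambda\log Z(1,w;2,0)$ converge to $\phi_z(1,w)$ under $\nu$, locally uniformly.
The product of these two kernels integrates to at most $e^{-\lambda}$ on $A$, so $\phi_z(1,\cdot)\le-\frac12$.
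Controlling large $|w|$ by $\calU$, we get $V_\pm\le e^{-\lambda(1/2-\e)}$ with $\nu$-probability tending to $1$.
Hence $\P[A]\le2P(\frac12-\e)^2$ for large $n$.

Conversely, let $V_+':=\int Z(1+\e,w;2+\e,0)\,\d w$.
Apply the semigroup property at the times $1$ and $1+\e$, and split the integral according to whether both points lie in $[-3,3]$.
On $\calU(\eta,\e)$ with small $\eta$, this gives $Z(0,0;2+\e,0)\le e^{\lambda\e}V_-V_+'+e^{-2\lambda}$.
By Lemma~\ref{l.gauss}(a), $P(\frac12+\e)^2$ is at most twice the probability of $A$ with parameters $((1+\e/2)T,\lambda)$.

Changing $T$ and $\lambda$ by factors $1+O(\e)$ changes $G$ by a factor $1+O(\e)$.
Apply the two bounds with $\lambda$ replaced by $\lambda/(\frac12\mp\e)$, and let $\e\to0$.
This gives $-\log P(1)\sim\frac12G(T,2\lambda)$.
\end{proof}

\appendix

\section{The explicit minimizers}
\label{s.explicit}

We prove Theorem~\ref{t.explicit}.
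Let $\alpha:=2$ if $z=\infty$, and $\alpha:=5/2$ if $z=0$.
The argument applies to any positive multiple of the cost $\rho_+^\alpha$.
The form of $\rho_z$ follows the ansatz of \cite{MKV16,KMS16} for $\alpha=2$.

From \eqref{e.param}, for $z=\infty$ we have $\d t=\frac4\pi\sin^2\vartheta\,\d\vartheta$, $\dot\ell=\cot\vartheta$, and $\int_0^tq=\vartheta/\pi$.
For $z=0$ we have $\d t=\frac32\sin^3\vartheta\,\d\vartheta$, $\dot\ell=\sqrt2\cot\vartheta$, and $\int_0^tq=\frac12(1-\cos\vartheta)$.
In both cases
\begin{align*}
	\ell\ddot\ell=-2q,
	\qquad
	q^{\alpha-1}\ell\text{ is constant},
	\qquad
	\int_0^2q\,\d t=1,
	\qquad
	\ell\in H^1[0,2],
	\qquad
	|\dot\ell/\ell|\le\frac C{\min\{t,2-t\}}.
\end{align*}

Let $\phi^*$ denote the right side of \eqref{e.explicit}, and let $\psi(t,x):=-\int_0^tq-\dot\ell x^2/(2\ell)$.
Then $\rho_\psi=q(1-x^2/\ell^2)\le\rho_z$.
Along any $H^1$ path,
\begin{align*}
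	\tfrac\d{\d t}\psi(t,\gamma)=\tfrac12(\partial_x\psi+\dot\gamma)^2-\tfrac12\dot\gamma^2-\rho_\psi\ge-\tfrac12\dot\gamma^2-\rho_z,
\end{align*}
with equality for $\gamma=a\ell$ and $|a|\le1$.
An $H^1$ path that starts at $0$ has $\gamma(t)^2=o(t)$, and similarly at $t=2$ if it ends at $0$.
So the term $\dot\ell\gamma^2/(2\ell)$ vanishes at these endpoints.
It follows that $\phi^*=\psi$ in the lens and that $\phi^*(2,0)=-1$.
Moreover, each path $a\ell$ with $|a|\le1$ has action exactly $1$ on $[0,2]$.

The pair $(\phi^*,\rho_z)$ is admissible.
Since $0\le\rho_z\le q$, we have $h^0-\int_0^tq\le\phi^*\le h^0$, which gives \eqref{e.A2}.
For the same reason, $\phi^*(t,x)$ is within $\int_s^tq$ of the function $\sup_y\{\phi^*(s,y)-\frac{(x-y)^2}{2(t-s)}\}$, which is continuous for $t>s$.
Hence $\phi^*$ is continuous.
Extending paths by straight segments gives \eqref{e.A1}.

Now let $(\phi,\rho)$ be any admissible pair, and put $w(a):=(1-a^2)_+^{\alpha-1}$.
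Integrate \eqref{e.alongpath} along $a\ell$ over $[t_1,t_2]\subset(0,2)$, integrate against $w(a)\,\d a$, and remove the mollifier.
Then let $t_1\to0$ and $t_2\to2$, using \eqref{e.A2}, $\ell(t)^2=o(t)$, and \eqref{e.A3}. We obtain
\begin{align*}
	\int w(a)\int_0^2\big(\tfrac12a^2\dot\ell^2+\rho(t,a\ell)\big)\,\d t\,\d a\ge\int w(a)\,\d a,
\end{align*}
with equality when $\rho=\rho_z$.
Since $\rho_z^{\alpha-1}$ is a constant multiple of $w(x/\ell)/\ell$, this says that $\iint\rho_z^{\alpha-1}(\rho-\rho_z)\ge0$.
By strict convexity, $\iint\rho^\alpha\ge\iint\rho_z^\alpha$, with equality only if $\rho=\rho_z$.

So $(\phi^*,\rho_z)$ is a minimizer, and every minimizer has $\rho=\rho_z$.
As $\rho_z$ is continuous on $(0,2)\times\R$, integrating \eqref{e.alongpath} along any $H^1$ path from the origin and using \eqref{e.A2} shows that every minimizer satisfies $\phi\ge\phi^*$.
Thus $\phi_z=\phi^*$.
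Finally, $\iint\rho_z^\alpha=q^{\alpha-1}\ell\int_{-1}^1(1-a^2)^\alpha\d a$, which gives
\begin{align*}
	\iint\rho_\infty^2=\frac1{2\pi}\cdot\frac{16}{15}=\frac8{15\pi},
	\qquad
	\iint\rho_0^{5/2}=\frac1{3\sqrt6}\cdot\frac{5\pi}{16}=\frac{5\pi}{48\sqrt6}.
\end{align*}
Hence $I(\cost_\infty)=\frac4{15\pi}$ and $I(\cost_0)=\frac1{12}$.
\qed

\end{document}
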